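\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{athm}{Theorem}
\renewcommand{\theathm}{\Alph{athm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{nota}[thm]{Notation}

\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bA}{\mathbb{A}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\fG}{\mathfrak{G}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\tS}{\tilde S}
\newcommand{\Lout}{\Lambda^{\mathrm{out}}}
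\newcommand{\Br}{\mathrm{Br}}
\DeclareMathOperator{\Sel}{Sel}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Inj}{Inj}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Var}{Var}

\title{Hurwitz spaces and Selmer groups of elliptic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the space of smooth Weierstrass surfaces of height $h$ endowed with a fixed number of $n$-Selmer classes. We prove that its $i$\textsuperscript{th} Betti number is at most $C^{i+1}$, with $C$ independent of $h$ and of the characteristic. The proof exhibits this space, cohomologically, as a Hurwitz space whose branch points are allowed to collide. We deduce that the Bhargava--Kane--Lenstra--Poonen--Rains heuristics and the minimalist conjecture hold for the family of \emph{all} elliptic curves over $\F_q(t)$, when first the height and then $q$ tend to infinity.
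\end{abstract}

\maketitle

\section{Introduction}
In \cite{Bianchi} Bianchi studies Hurwitz spaces whose branch points may collide, the permitted collisions being recorded by a partially multiplicative quandle. If no collision is permitted, one obtains the classical Hurwitz spaces of Ellenberg, Venkatesh and Westerland \cite{EVW}. Much of the interest in the homology of these spaces comes from arithmetic: a bound on Betti numbers which is uniform in the number of branch points controls the distribution of class groups of quadratic function fields \cite{EVW}, and of Selmer groups in families of quadratic twists \cite{EL}.

The standard conjectures on Selmer groups and ranks concern the family of all elliptic curves, and this family has remained outside the theory. An elliptic surface of height $h$ has in general $12h$ singular fibres but only $10h-2$ moduli, so the singular fibres cannot move freely and the moduli space is not a covering of a configuration space.

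In this article we show that the moduli space nevertheless has the cohomology of a Hurwitz space \emph{with collisions}. The branch points of the surface $y^2=x^3+A(t)x+B(t)$ will be the zeros of $B$; the coefficient $A$ will only be visible where some of them collide.

\subsection{Statement of results}
For $h\ge1$ let $W_h$ be the affine space of pairs $(A,B)$ of binary forms of degrees $4h$ and $6h$, also regarded as polynomials in $t$. A pair defines a projective Weierstrass surface $X\to\bP^1$ with equation $y^2=x^3+Ax+B$. We denote by $U_h\subset W_h$ the open subset on which $X$ is smooth; it contains all pairs with squarefree discriminant. Let $\Sel_h^{n,r}\to U_h$ be the finite \'etale covering with fibre $H^2(X;\Z/n)^r$. The first main result is the following.

\begin{athm}[Theorem \ref{thm:betti}]
\label{thm:A}
Let $n,r\ge1$ and let $\ell\equiv1\pmod{6n}$ be a prime. There is a constant $C=C(n,r,\ell)$ such that, over $\C$ and over $\overline{\F}_p$ for every $p\nmid 6n\ell$, we have
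\[
\dim H^i(\Sel_h^{n,r};\F_\ell)\le C^{i+1}\qquad\text{for all }h\ge1\text{ and }i\ge0.
\]
\end{athm}

A point of $U_h(\F_q)$ gives an elliptic curve $E$ of height $h$ over $\F_q(t)$. Theorem \ref{thm:A} allows us to estimate the moments of its Selmer group $\Sel_n(E)$ with an error term that does not depend on $h$. We write $\Inj$ for the set of injective homomorphisms.

\begin{athm}[Subsection \ref{subsec:moments}]
\label{thm:B}
Let $\Gamma$ be a $\Z/n$-module generated by $r\ge1$ elements. There is a constant $C=C(n,r)$ such that for all $h>r$ and all $q>C$ coprime to $6n$ we have
\[
\Bigg|\,\frac1{|U_h(\F_q)|}\sum_{E\in U_h(\F_q)}|\Inj(\Gamma,\Sel_n(E))|\ -\ |\Sym^2\Gamma|\,\Bigg|\le\frac C{\sqrt q}.
\]
In particular, for $h\ge2$ the average size of $\Sel_n(E)$ on $U_h(\F_q)$ is $\sum_{d\mid n}d+O_n(q^{-1/2})$ as $q\to\infty$, uniformly in $h$.
\end{athm}

The last result concerns all elliptic curves, with no condition on their reduction.

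\begin{athm}[Subsections \ref{subsec:distribution} and \ref{subsec:ranks}]
\label{thm:C}
Let $E$ be chosen uniformly among the isomorphism classes of elliptic curves of height $h$ over $\F_q(t)$. Let $h$ and $q$ tend to infinity in any manner, with $q$ coprime to $6$.
\begin{enumerate}
\item For each $n$, if $q$ stays coprime to $n$, then the distribution of $\Sel_n(E)$ converges to the one predicted in \cite{BKLPR}.
\item The probability that the algebraic and analytic ranks of $E$ are both $0$ tends to $\frac12$, and so does the probability that they are both $1$.
\end{enumerate}
Moreover the $\limsup$ and the $\liminf$, for $h\to\infty$, of the average algebraic rank both tend to $\frac12$ as $q\to\infty$.
\end{athm}

In particular one may let first $h$ and then $q$ tend to infinity, which is the order of limits in \cite{EVW}. For instance, for every $\epsilon>0$ and every sufficiently large, \emph{fixed} $q$ coprime to $6$, the elliptic curves over $\F_q(t)$ of rank at least $2$ have upper density at most $\epsilon$.

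\subsection{Outline of the article}
In Section \ref{sec:hurwitz} we bound the Betti numbers of the classical Hurwitz spaces of an affine quandle, and of certain coverings of them. In Section \ref{sec:surfaces} we obtain bounds for $\Sel_h^{n,r}$ which are exponential in $h$.

In Section \ref{sec:isotrivial} we express the cohomology of $\Sel_h^{n,r}$ by a complex of sheaves on the subspace $\{A=0\}$, which we stratify by the multiplicities of the zeros of $B$. A stratum of codimension $e$ only contributes in degrees $\ge e$.

The main step is in Section \ref{sec:local}, where we describe the complex along such a stratum. It is a summand of the tensor product of a local system of Hurwitz type with a local factor coming from surfaces of height at most $2e+2$. The exponential bounds of Section \ref{sec:surfaces} therefore become exponential in $e$ rather than in $h$.

In Section \ref{sec:betti} we prove Theorem \ref{thm:A}, and in Section \ref{sec:arithmetic} we deduce Theorems \ref{thm:B} and \ref{thm:C}. Two computations are deferred to Appendix \ref{sec:deferred}.

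\subsection{Motivation}
Bhargava and Shankar conjectured that the average size of $\Sel_n$ is $\sum_{d\mid n}d$, and proved this over $\bQ$ for $n\le5$, see \cite{BS}. The full distribution was predicted in \cite{PR,BKLPR}. Over a fixed field $\F_q(t)$, parametrisations of genus one curves give bounds on the average for small $n$, see \cite{dJ} for $n=3$ and \cite{HLN} for $n=2$.

For general $n$, the closest earlier results are of two kinds. Landesman \cite{Landesman} and Feng--Landesman--Rains \cite{FLR} treat all elliptic curves, but let $q\to\infty$ with the height fixed. We use their computation of the monodromy and their identification of the limit distribution; our contribution is the uniformity in $h$. Ellenberg--Landesman \cite{EL} let the height grow first, but only among the quadratic twists of a fixed abelian variety.

For quadratic twists, Landesman and Levy \cite{LL1,LL2} have also computed the stable homology, and hence the exact moments for fixed, large $q$. We do not reach the analogous statement: Theorem \ref{thm:A} is a uniform bound, not a computation of stable homology, and so the term $C/\sqrt q$ remains in Theorem \ref{thm:B}.

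From \cite{Bianchi} we take the point of view, rather than a specific theorem. The relation between Hurwitz spaces and perverse sheaves on symmetric powers is developed in \cite{KS}. The idea of bounding Betti numbers by Euler characteristics of linear sections is due to Katz \cite{Katz}, see also \cite{SFFK}.

\tableofcontents

\section{Hurwitz spaces of affine quandles}
\label{sec:hurwitz}
Until the end of Section \ref{sec:betti} we fix a multiple $n$ of $6$, an integer $r\ge0$ and a prime $\ell\equiv1\pmod n$, and we write $\F=\F_\ell$. The letter $C$ denotes a constant depending only on $n,r,\ell$, which may increase from line to line.

\begin{nota}
\label{nota:summand}
For a finite set $Y$ with a group action we denote by $\F[Y]$ the permutation module; we use the same notation for finite \'etale coverings. We will repeatedly use that $\F[Y']$ is a direct summand of $\F[Y]$ in two cases: if $Y'\subset Y$ is an invariant subset, and if $Y\to Y'$ is an equivariant surjection of finite $\Z/n$-modules. In the second case one averages over the fibres.
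\end{nota}

\subsection{Classical Hurwitz spaces}
Let $\zeta$ be a primitive sixth root of unity, and note that $1-\zeta$ is a unit of $\Z[\zeta]$. We set $\Q=(\Z[\zeta]/n)^r$, and identify $\Q$ with the conjugacy class $\Q\times\{\zeta\}$ of the group $G=\Q\rtimes\langle\zeta\rangle$. The generator $\sigma_j$ of the braid group $\Br_m$ acts on $\Q^m$ by
\[
(v_j,v_{j+1})\mapsto\big((1-\zeta)v_j+\zeta v_{j+1}\,,\,v_j\big).
\]
For $u\in\F^\times$ we denote by $\F\langle u\rangle$ the character on which each $\sigma_j$ acts as $u$.

\begin{prop}
\label{prop:EVW}
For all $i,m\ge0$ and $u\in\F^\times$ we have
\[
\dim H^i(\Br_m;\F[\Q^m]\otimes\F\langle u\rangle)\le C^{i+1}.
\]
\end{prop}
\begin{proof}
By duality we may consider the groups $H_{i,m}=H_i(\Br_m;\F[\Q^m]\otimes\F\langle u\rangle)$, which form a bigraded ring.

Let first $u=1$. If a subgroup $G'\subset G$ meets $\Q\times\{\zeta\}$, the intersection is a coset of the $\Z[\zeta]$-module $G'\cap\Q$, hence a single conjugacy class of $G'$. This is the non-splitting condition of \cite{EVW}. Since $|G|$ is invertible in $\F$, by \cite[Theorem 6.1]{EVW} there are constants $c_1,c_2$ and $d\ge1$ such that $H_{i,m}\cong H_{i,m+d}$ for $m>c_1i+c_2$. Moreover $\Br_m$ has a classifying space with at most $2^m$ cells, so $\dim H_{i,m}\le(2|\Q|)^m$. The two facts give the bound.

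For $u\neq1$ we use a standard vanishing argument, compare with \cite{ES}. Let $m_0=|\Q|+1$. For $m\ge m_0$ every orbit in $\Q^m$ contains a sequence with two equal, adjacent entries, which is fixed by some $\sigma_j$; hence $H_{0,m}=0$. We show by induction on $i$ that $H_{i,m}=0$ for $m\ge(i+1)(m_0+1)$. The arc complex of \cite[Section 5]{EVW} gives a spectral sequence
\[
E^1_{a,b}=\F[\Q^{a+1}]\otimes H_{b,m-a-1}\ \Rightarrow\ H_{a+b,m}\qquad\text{for }a+b<m-2.
\]
If $m\ge i(m_0+1)+2$, the terms with $a+b=i$ and $a\ge1$ vanish, so the product $H_{0,1}\otimes H_{i,m-1}\to H_{i,m}$ is surjective. If $m\ge(i+1)(m_0+1)$ we can apply this $m_0$ times, and $H_{i,m}$ is a quotient of $H_{0,m_0}\otimes H_{i,m-m_0}=0$.
\end{proof}

\subsection{Extensions by trivial modules}
\begin{defn}
\label{defn:Y}
Let $Z$ be a finite $\Z/n$-module with trivial action of $\Br_m$, and let $\theta\colon Z\to\Q$ be additive. We define $\Br_m$-modules
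\[
Y(\theta)=\Big\{(v,z)\in\Q^m\times Z\ \Big|\ \sum_{j=1}^m\zeta^{j-1}v_j=\theta(z)\Big\},\qquad Y_0=\ker\big(Y(\theta)\to Z\big).
\]
\end{defn}

\begin{lem}
\label{lem:splitting}
Let $m\ge5$ and let $0\to Z'\to N\to Y(\theta)\to0$ be an exact sequence of finite $\Z/n[\Br_m]$-modules, with trivial action on $Z'$. Then $N$ has a submodule $\tilde Y_0$ mapping isomorphically onto $Y_0$.
\end{lem}
The proof is a computation with the braid relations, see Appendix \ref{subsec:splitting}.

\begin{prop}
\label{prop:extension}
For $N$ as in Lemma \ref{lem:splitting} and any character $\chi\colon\Br_m\to\{\pm1\}$ we have
\[
\dim H^i(\Br_m;\F[N]\otimes\chi)\le|Z|^2\,|Z'|\,C^{i+1}.
\]
\end{prop}
\begin{proof}
The quotient $N'=N/\tilde Y_0$ is an extension of $Z$ by $Z'$, so $\Br_m$ acts on it through an abelian group of exponent dividing $n$. Since $\F$ contains the $n$\textsuperscript{th} roots of unity, $\F[N']\otimes\chi$ is a sum of $|Z||Z'|$ characters $\F\langle u\rangle$. Now $N$ embeds in $Y(\theta)\times N'\subset\Q^m\times Z\times N'$, and Proposition \ref{prop:EVW} applies.
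\end{proof}

\section{Spaces of elliptic surfaces}
\label{sec:surfaces}
We work over $k=\C$, or over $k=\overline{\F}_p$ with $p\nmid n\ell$. Cohomology is \'etale, and we omit Tate twists.

The complement of $U_h$ in $W_h$ is a hypersurface. Indeed singular points of $X$ lie on $\{y=0\}$, and being singular at a given $(t,x)$ imposes three independent affine linear conditions on $(A,B)$. The incidence variety is therefore irreducible of dimension $\dim W_h-1$, and its projection to $W_h$ is proper and generically finite.

\begin{nota}
\label{nota:cF}
Let $f\colon X\to W_h$ be the universal surface. We denote by $\Lambda$ the restriction of $R^2f_*\Z/n$ to $U_h$: it is a lisse sheaf of free $\Z/n$-modules of rank $12h-2$. We regard the determinant of $\Lambda/3\Lambda$ as a character $\delta$ with values in $\{\pm1\}\subset\F^\times$. We fix $\varepsilon\in\{0,1\}$ and set
\[
\cF=\cF_h=\F[\Lambda^r]\otimes\delta^\varepsilon.
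\]
\end{nota}
For $\varepsilon=0$ we have $H^*(U_h;\cF)=H^*(\Sel_h^{n,r};\F)$. The case $\varepsilon=1$ will control the parity of the rank.

\begin{prop}
\label{prop:euler}
For every affine subspace $\Pi\subseteq W_h$ we have $|\chi_c(U_h\cap\Pi,\cF)|\le C^h$.
\end{prop}
The proof is in Appendix \ref{subsec:euler}. The next lemma converts such a bound into bounds on global and local cohomology.

\begin{lem}
\label{lem:complexity}
Let $j\colon V^\circ\to V=\bA^d$ be the complement of the zero set of a non-zero polynomial. Let $\cG$ be a lisse $\F$-sheaf on $V^\circ$ with $|\chi_c(V^\circ\cap\Pi,\cG)|\le c$ for all affine subspaces $\Pi\subseteq V$.
\begin{enumerate}
\item The total dimension of $H^*(V^\circ;\cG)$ is at most $2(d+1)c$.
\item Let $V'\subseteq V$ be a linear subspace, and $i_0\colon\{0\}\to V'$ the inclusion. The cohomology of $i_0^!\big((Rj_*\cG)|_{V'}\big)$ has total dimension at most $2^{2d+1}c$.
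\end{enumerate}
\end{lem}
\begin{proof}
We may assume $d\ge1$, and we use two facts. First, if $u$ is the inclusion of the complement of a hypersurface, then $u_!$ and $Ru_*$ preserve perverse sheaves \cite[4.1.3]{BBD} and induce the same map of Grothendieck groups; similarly $\chi=\chi_c$ \cite{Laumon}. This also holds with finite coefficients, because the restriction of $Ru_*$ to the hypersurface is the fibre of an endomorphism of the tame nearby cycles.

Second, let $\cP$ be perverse on $V$ and let $H$ be a general affine hyperplane. Then $\cP|_H[-1]$ is perverse, and the relative cohomology $H^*(V,H;\cP)$ is concentrated in degree $0$ \cite[Lemma 3.3 and its proof]{Beilinson}. Its dimension is $\chi_c(V\setminus H,\cP)$, which is thus non-negative.

For (1) apply the second fact to $Rj_*\cG[d]$ along a general flag of affine subspaces. Then $R\Gamma(V^\circ,\cG)$ is an iterated extension of $d+1$ complexes, each concentrated in one degree. By the first fact each has dimension at most $2c$.

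For (2) apply the second fact to the simple constituents of a perverse sheaf $\cP$, with $0\notin H$: the skyscraper sheaf at $0$ occurs in $\cP$ at most $\chi_c(V\setminus H,\cP)$ times. Choose coordinates with $V'=\{x_1=\dots=x_a=0\}$, and let $u_b$ be the inclusion of $\{x_b\ne0\}$. Up to a shift, the complex in (2) is obtained from $Rj_*\cG[d]$ by applying the cone of $u_{b!}u_b^*\to\mathrm{Id}$ for all $b\le a$, and then the fibre of $\mathrm{Id}\to Ru_{b*}u_b^*$ for all $b>a$. It is therefore an iterated extension of shifts of $2^d$ perverse sheaves $\cP_J$, indexed by subsets $J\subseteq\{1,\dots,d\}$. In the Grothendieck group, $\pm\cP_J$ is the extension by zero of $\cG$ from $V^\circ\cap\{x_b\neq0\text{ for }b\in J\}$. By inclusion and exclusion $\chi_c(V\setminus H,\cP_J)\le2^{d+1}c$, and summing over $J$ gives the claim.
\end{proof}

In particular we have
\begin{equation}
\label{eq:global}
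\dim H^*(U_h;\cF)\le C^h.
\end{equation}

\section{Restriction to isotrivial surfaces}
\label{sec:isotrivial}
In this section we pass from $U_h$ to the linear subspace $L=\{A=0\}\subset W_h$, of dimension $6h+1$. Let $j\colon U_h\to W_h$ be the inclusion, and set
\[
K=(Rj_*\cF)|_L.
\]
Roughly speaking, $K$ computes the cohomology of the part of $U_h$ lying in a thin neighbourhood of $L$.

\begin{lem}
\label{lem:contraction}
There is an isomorphism $H^*(U_h;\cF)\cong H^*(L;K)$.
\end{lem}
\begin{proof}
Both $Rj_*\cF$ and $K$ are equivariant for the action $\lambda\cdot(A,B)=(\lambda^4A,\lambda^6B)$ of $\Gm$. It suffices to recall the contraction lemma: the cohomology of an equivariant complex $\cG$ on $V=W_h$ or $V=L$ is its stalk at $0$.

To see this we may assume $\cG_0=0$. The action extends to a map $\bA^1\times V\to V$, and the pullback of $\cG$ is $u_!\F\boxtimes\cG$, where $u\colon\Gm\to\bA^1$ is the inclusion. This has no cohomology, by the K\"unneth formula. Restricting to $\{1\}\times V$, the identity of $H^*(V;\cG)$ factors through zero.
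\end{proof}

\subsection{Filtration by collisions}
\begin{defn}
\label{defn:type}
A \emph{type} is a sequence $\mu=(m_\infty;m_1,m_2,\dots)$ of natural numbers with $m_\infty+\sum_a am_a=6h$. We denote by $S_\mu$ the smooth affine variety of sequences $(c,D_1,D_2,\dots)$, where $c\in\Gm$ and the $D_a$ are monic, squarefree and pairwise coprime polynomials of degrees $m_a$. We define
\[
\iota\colon S_\mu\to L,\quad B=c\prod_aD_a^a;\qquad\qquad e(\mu)=m_\infty+\sum_a(a-1)m_a.
\]
\end{defn}
The map $\iota$ is a universal homeomorphism onto a locally closed subset of codimension $e(\mu)$. These subsets, together with $\{0\}$, stratify $L$. There are at most $2^{e+1}$ types with $e(\mu)=e$.

\begin{prop}
\label{prop:strata}
The complex $\iota^!K$ on $S_\mu$ is concentrated in degrees $\ge e(\mu)$. For $i\le h$ we have
\[
\dim H^i(U_h;\cF)\le\sum_{e(\mu)\le i}\dim H^i(S_\mu;\iota^!K).
\]
\end{prop}
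\begin{proof}
The complex $Rj_*\cF[\dim W_h]$ is perverse, and restriction to a hyperplane has perverse amplitude $[-1,0]$, see \cite[4.1.10]{BBD}. Hence $K[\dim L]$ lies in ${}^pD^{\ge0}$, and so does $\iota^!K[\dim L]$. An object of ${}^pD^{\ge0}(S_\mu)$ has no cohomology sheaves in degrees below $-\dim S_\mu$, whence the first claim. For the same reason the stratum $\{0\}$ only contributes in degrees $\ge6h+1$. The second claim follows from Lemma \ref{lem:contraction} and the long exact sequences of cohomology with supports.
\end{proof}

\subsection{The outer cohomology}
Let $S=S_\mu$ with $m_1\ge1$. For a point of $S$ let $P\subset\bP^1$ be the zero set of $B$. The surface $y^2=x^3+B$ is singular precisely at the points $x=y=0$ over the multiple zeros of $B$. We denote by $\Sigma\subset X_S$ the union of these points, and by $g\colon X_S\setminus\Sigma\to S$ the smooth family formed by their complements.

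Let $\cV$ be the local system on $\bP^1\setminus P$ given by $H^1(-;\Z/n)$ of the elliptic fibres. It is associated with the covering $w^6=B$ and the module $\Z[\zeta]/n$; we choose this identification so that the monodromy around a simple zero is $\zeta$.

\begin{lem}
\label{lem:outer}
The sheaves $R^ig_!\Z/n$ and $R^ig_*\Z/n$ are lisse and commute with base change. We have $R^3g_!\Z/n=0$ and $R^1g_*\Z/n=0$. The sheaf $\Lout:=R^2g_*\Z/n$ is the sum of the constant sheaf $(\Z/n)^2$ and of the sheaf with stalks $H^1(\bP^1\setminus P;\cV)$. If $k=\overline{\F}_p$, the same holds over the Witt vectors of $k$.
\end{lem}
\begin{proof}
All fibres of $X_s\to\bP^1$ are irreducible, and the singular ones are cuspidal. Using the zero section, the direct image of $\Z/n$ on $\bP^1$ splits as the sum of $\Z/n$, of $\Z/n[-2]$ and of the extension by zero of $\cV[-1]$. The set $P$ is finite \'etale over $S$ and $\cV$ is tame along it, so the cohomology of $X_s$ is lisse on $S$; the same follows for $X_s\setminus\Sigma$ with compact supports.

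Removing $\Sigma$ does not change compactly supported cohomology in degrees $\ge2$. In degree $3$ we thus obtain the coinvariants of $\cV$, which vanish because $1-\zeta$ is a unit. In degree $2$ we obtain $(\Z/n)^2\oplus H^1_c(\bP^1\setminus P;\cV)$. The claims on $R^ig_*$ follow by Poincar\'e duality for $g$.
\end{proof}

\section{The local structure along a stratum}
\label{sec:local}
In this section we assume $h\ge2$ and fix a type $\mu$ with $e=e(\mu)\le h$; we write $S=S_\mu$. Let $k_1,\dots,k_s\ge2$ be the multiplicities of the multiple zeros of $B$ in $\bP^1$, and let $\kappa=\sum k_i$. Note that $\kappa\le2e$ and $m_1\ge4h$. Our aim is to describe $\iota^!K$.

We will use that the smooth base change theorem extends to regular morphisms of noetherian schemes, since by Popescu's theorem these are locally limits of smooth morphisms. This applies to completions of excellent rings.

\subsection{Comparison with a family of small height}
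\begin{nota}
\label{nota:T}
Consider the finite \'etale covering of $S$ parametrising an ordering $p_1,\dots,p_s$ of the multiple zeros, with $p_i$ of multiplicity $k_i$, and a sixth root of the leading Taylor coefficient of $B$ at each $p_i$. The local coordinate at $p_i$ is $\tau=t-p_i$, or $\tau=1/t$ if $p_i=\infty$. Let $\tS$ be a connected component of this covering, and let $B_S$ be the tautological form on it.

Let $R=\cO(\tS)[[a,b]]$, where $a=(a_i)$ and $b=(b_i)$ are the coordinates of $W_h$, and let $T=\operatorname{Spec}R$. We have a regular morphism
\[
T\to W_h,\qquad A=\sum a_it^i,\quad B=B_S+\sum b_it^i.
\]
We denote by $T^\circ$ and $T_L$ the preimages of $U_h$ and $L$. The ideals of $T_L$ and $\tS$ in $R$ are $I=(a)$ and $\fm=(a,b)$.
\end{nota}

\begin{defn}
\label{defn:model}
Let $h'=\kappa+2$. Fix a polynomial $B'\in k[t]$ of degree $6h'$ with $s$ zeros of multiplicities $k_1,\dots,k_s$, all other zeros being simple. The \emph{model} is the affine subspace $V\subset W_{h'}$ of pairs $(A,B)$ with $\deg A<\kappa$ and $\deg(B-B')<\kappa$. We take $(0,B')$ as its origin, and set $V_L=V\cap\{A=0\}$ and $V^\circ=V\cap U_{h'}$.
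\end{defn}

\begin{lem}
\label{lem:normalform}
There are formal coordinates $\alpha,\beta$ at $0\in V$, each consisting of $\kappa$ functions, with $V_L=\{\alpha=0\}$, and a morphism $\psi\colon T\to\operatorname{Spec}k[[\alpha,\beta]]\to V$, such that:
\begin{enumerate}
\item $R=\cO(\tS)[[\alpha,\beta,\alpha',\beta']]$ for suitable further variables $\alpha',\beta'$, and $I=(\alpha,\alpha')$;
\item the completions of $X_T$ and of $X'_T:=\psi^*X_V$, along the singular points of the fibres over $\tS$, are isomorphic over $T$;
\item $\psi^{-1}(V^\circ)=T^\circ$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix $i$ and work in $R[[\tau]]$. Call a polynomial in $\tau$ \emph{short} if its degree is less than $k_i$. By Weierstrass preparation and the choice of the sixth root, $B=w^6(\tau^{k_i}+\beta_0)$ with $w$ a unit and $\beta_0\in\fm R[\tau]$ short. After rescaling $x$ and $y$, the equation becomes
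\[
y^2=F_0+w^{-4}Ax,\qquad F_0=x^3+\tau^{k_i}+\beta_0.
\]
By Weierstrass division, each element of $I^\nu R[[\tau,x]]$ can be written as $c_0+c_1x+c_2F_0+c_3\partial_xF_0$, where $c_0,\dots,c_3$ have coefficients in $I^\nu$ and $c_0,c_1$ are short. Suppose that the right-hand side of the equation differs by such an element, with $\nu\ge1$, from $F_0+d_0+d_1x$, where $d_0,d_1\in IR[\tau]$ are short. Substitute $x-c_3$ for $x$ and multiply by $1-c_2$, which is a square and can be absorbed in $y$. This replaces $d_0,d_1$ by $d_0+c_0,d_1+c_1$, and the new error lies in $I^{\nu+1}$. In the limit we obtain the normal form
\[
y^2=x^3+\alpha_i(\tau)x+\tau^{k_i}+\beta_i(\tau),
\]
with $\alpha_i\in IR[\tau]$ and $\beta_i\in\fm R[\tau]$ short. Modulo $\fm^2$ and $\tau^{k_i}$ we have $\alpha_i\equiv w^{-4}A$ and $\beta_i\equiv w^{-6}(B-B_S)$.

Let $\alpha$ and $\beta$ be the coefficients of all $\alpha_i$ and $\beta_i$. Since $\kappa\le4h+1$, the map taking a form of degree $4h$ or $6h$ to its jets of length $k_i$ at the points $p_i$ is surjective, with kernel free over $\cO(\tS)$. The formal inverse function theorem gives (1).

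The same procedure applies to the completion of $V$ at $0$, where the map to jets is bijective. It gives coordinates $\alpha,\beta$ in which the family has the same normal forms. Matching coordinates defines $\psi$ and proves (2). Finally, by properness every singular point of a fibre of $X_T$ or $X'_T$ specialises to a singular point over $\tS$, hence lifts to the completion. Thus (2) implies (3).
\end{proof}

\subsection{Gluing}
Roughly speaking, the surfaces $X$ and $X'$ have the same Milnor fibres and differ outside them. If we remove the Milnor fibres and glue the two remainders, we get a family of manifolds that does not degenerate. The sheaf $N$ below plays the role of its second cohomology.

Since $R$ is $\fm$-adically complete, lisse sheaves on $\tS$ extend uniquely to $T$.

\begin{prop}
\label{prop:gluing}
There is an exact sequence of lisse sheaves of $\Z/n$-modules on $\tS$
\[
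0\to Z'\to N\to\Lout\to0,
\]
with $Z'$ constant of order at most $n^{12h'}$, and there is a character $\chi\colon\pi_1(\tS)\to\{\pm1\}$, such that the following holds. Setting $\cG=\F[N^r]\otimes\chi$, the pullback of $\cF_h$ to $T^\circ$ is a direct summand of $\psi^*\cF_{h'}\otimes\cG$.
\end{prop}
\begin{proof}
Let $\bar\eta$ be the spectrum of an algebraic closure of the fraction field of $R$, with group of automorphisms $\fG$. Let $\bar T$ be the normalisation of $T$ in $\bar\eta$, and let $\bar S\subset\bar T$ be the preimage of $\tS$; it is connected, because $R$ is complete. We regard $\Lambda=H^2(X_{\bar\eta};\Z/n)$ and $\Lambda'=H^2(X'_{\bar\eta};\Z/n)$ as $\fG$-modules.

Let $\Psi$ be the restriction to $X_{\bar S}$ of the derived direct image of $\Z/n$ along $X_{\bar\eta}\to X_{\bar T}$. The local rings of $\bar T$ are strictly henselian, with generic point $\bar\eta$. By proper base change $R^2f_*\Psi$ is therefore the constant sheaf $\Lambda$ on $\bar S$, and by smooth base change $\Z/n\to\Psi$ is an isomorphism away from $\Sigma$. Set
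\[
M=R^2f_*\big(R\underline\Gamma_\Sigma\Psi\big),\qquad\Phi=R^2f_*\big(\Psi|_\Sigma\big).
\]
By Lemma \ref{lem:outer} we have $\fG$-equivariant exact sequences
\[
0\to M\xrightarrow{\rho}\Lambda\to\Lout,\qquad R^2g_!\Z/n\to\Lambda\xrightarrow{\pi}\Phi\to0.
\]
All terms are constant sheaves on $\bar S$, that is, $\fG$-modules. The map $\Lambda\to\Lout$ is surjective. Indeed it is Poincar\'e dual to the specialisation map $H^2(X_s)\to H^2(X_{\bar\eta})$ for $s\in\bar S$, and this is injective because the vanishing cycles of an isolated hypersurface singularity of dimension $2$ lie in degree $2$ \cite[Expos\'e I, Section 4]{SGA7}.

We next use the variation, as in \cite[Expos\'e XIII]{SGA7}. Let $\gamma\in\fG$ lie in the inertia group of a point $s\in\bar S$. Then $\gamma$ acts on $\Psi|_{X_s}$, compatibly with the trivial action on $\Z/n$. Hence $\gamma-1$ factors canonically through the cone of $\Z/n\to\Psi|_{X_s}$, which is supported on $\Sigma$. The groups $M$ and $\Phi$ can be computed on $X_s$, by the base change in Lemma \ref{lem:outer}. We obtain a map $\Var(\gamma)\colon\Phi\to M$ with
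\begin{equation}
\label{eq:var}
\gamma-1=\rho\circ\Var(\gamma)\circ\pi\qquad\text{on }\Lambda.
\end{equation}

By regular base change, $M$, $\Phi$, $\pi\rho$ and $\Var(\gamma)$ only depend on the completion of $X_T$ along $\Sigma$. By Lemma \ref{lem:normalform} they are the same for $X'_T$. We thus have an injection $\rho'\colon M\to\Lambda'$ and a surjection $\pi'\colon\Lambda'\to\Phi$ with $\pi'\rho'=\pi\rho$, satisfying \eqref{eq:var} with the same map $\Var(\gamma)$. Define
\[
\hat\Lambda=\Lambda\times_\Phi\Lambda',\qquad N=\hat\Lambda/(\rho,\rho')(M),\qquad Z'=\ker\pi'.
\]
By \eqref{eq:var} we have $(\gamma-1)\hat\Lambda\subseteq(\rho,\rho')(M)$, so $N$ is unramified at all points of $\tS$. These include all closed points of $T$, hence $N$ is a lisse sheaf on $T$.

The projection to $\Lambda$ exhibits $N$ as an extension of $\Lambda/\rho(M)=\Lout$ by $Z'$. Since $X'$ is a constant family over $\tS$, the second exact sequence above shows that $\fG$ acts trivially on $Z'$.

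Finally, $\hat\Lambda\to\Lambda$ is surjective and $\hat\Lambda\to\Lambda'\times N$ is injective. By Notation \ref{nota:summand}, $\F[\Lambda^r]$ is a summand of $\F[\Lambda'^r]\otimes\F[N^r]$. The same argument with $3$ in place of $n$ shows that $\Lambda/3\Lambda$ and $\Lambda'/3\Lambda'$ have a common submodule, with quotients that are lisse on $T$. Their determinants therefore differ by a character of $\pi_1(\tS)$, whose $\varepsilon$\textsuperscript{th} power we take as $\chi$.
\end{proof}

\begin{prop}
\label{prop:costalk}
Each cohomology sheaf of $\iota^!K$ is lisse on $S$, and its pullback to $\tS$ is a direct summand of a sum of at most $C^{e+1}$ copies of $\cG$.
\end{prop}
\begin{proof}
Let $z\colon\tS\to T_L$ be the inclusion. Consider the additive functor which takes a sheaf on $T^\circ$ to its derived direct image on $T$, restricts this to $T_L$, and applies $z^!$. It commutes with tensoring by $\cG$.

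The scheme $T_L$ is a completion of $\tS\times L$, which is smooth over $L$ of relative dimension $\dim S$. By regular base change the functor thus sends $\cF_h$ to $(\iota^!K)|_{\tS}[-2\dim S]$.

Now let $j'\colon V^\circ\to V$ be the inclusion and let $E=i_0^!\big((Rj'_*\cF_{h'})|_{V_L}\big)$, a complex of vector spaces. By Lemma \ref{lem:normalform} the maps $T\to V$ and $T_L\to V_L$ are regular, and the fibre of the latter over $0$ is $\operatorname{Spec}\cO(\tS)[[\beta']]$. By base change and purity, the functor sends $\psi^*\cF_{h'}$ to a shift of the constant complex $E$.

By Proposition \ref{prop:gluing}, $(\iota^!K)|_{\tS}$ is then a summand of a shift of $E\otimes\cG$. By Proposition \ref{prop:euler} and Lemma \ref{lem:complexity}, the cohomology of $E$ has dimension at most $2^{4\kappa+1}C^{\kappa+2}$. We conclude by recalling that $\kappa\le2e$.
\end{proof}

\section{Uniform bounds on Betti numbers}
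\label{sec:betti}
We keep the notation of Section \ref{sec:local}, and let $\cH$ be one of the cohomology sheaves of $\iota^!K$. In this section we prove the following proposition, and deduce Theorem \ref{thm:A}.

\begin{prop}
\label{prop:stratumbound}
For $0\le a\le h$ we have $\dim H^a(S;\cH)\le C^{a+e+1}$.
\end{prop}

\subsection{Reduction to the complex numbers}
We do not compare the cohomology of $U_h$ in different characteristics, but only that of the strata. Let $k=\overline{\F}_p$, and let $S^{\mathrm{ord}}\to S$ be the Galois covering which orders the zeros of each $D_a$. It is the product of $\Gm$ and an ordered configuration space of $\bA^1$, so it has a smooth compactification over $\Z$ with relative normal crossings boundary. Call a finite \'etale covering of $S$ \emph{tame} if its pullback to $S^{\mathrm{ord}}$ is tamely ramified along this boundary.

Tame coverings of $S^{\mathrm{ord}}$ lift uniquely and functorially to the Witt vectors of $k$ \cite[Appendix A]{LO}. Conversely, a lisse sheaf on $S^{\mathrm{ord}}$ over the Witt vectors is tame, by Abhyankar's lemma, and has the same cohomology on the special and on the geometric generic fibre \cite[Proposition 7.7]{EVW}. By descent and the Hochschild--Serre spectral sequence, these facts also hold for $S$.

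The covering $\tS$ and the sheaf $\Lout$ are defined over the Witt vectors, so they are tame. Once $\Lout$ is trivialised, $N$ and $\chi$ are trivialised by an abelian covering of exponent dividing $n$, so they are tame too. By Proposition \ref{prop:costalk} so is $\cH$. We can therefore lift $N$, $\chi$ and $\cH$, keeping both the exact sequence of Proposition \ref{prop:gluing} and the conclusion of Proposition \ref{prop:costalk}. We use no other property of $\cH$ below, so we may assume $k=\C$.

\subsection{Proof of Proposition \ref{prop:stratumbound}}
Forgetting $D_1$ gives a fibre bundle from $S$ to the product of $\C^\times$ and a coloured configuration space of at most $e$ points in $\C$. The latter is a covering of an uncoloured configuration space, whose degree is the number of orderings of the multiplicities, hence at most $2^e$. The base is therefore homotopy equivalent to a complex with at most $2^{2e+1}$ cells. By the Serre spectral sequence it suffices to prove the bound for a fibre $\Conf_{m_1}(\C\setminus P')$, where $P'$ is the set of multiple zeros in $\C$.

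Join the points of $P'$ to $\infty$ by disjoint rays, and stratify the fibre by the number $\nu$ of points lying on the rays. The $\nu$\textsuperscript{th} stratum is a submanifold of codimension $\nu$ with trivial normal bundle. It has at most $2^{\nu+e}$ components, each a classifying space for $\Br_m$, with $m=m_1-\nu$. By the Thom isomorphism it suffices to prove, for $\nu\le a$ and for each component, that
\begin{equation}
\label{eq:goal}
\dim H^{a-\nu}(\Br_m;\cH)\le C^{a+e+1}.
\end{equation}
Note that $m\ge3h\ge6$. We may let the $m$ points move in a closed disc $D$, while the other zeros of $B$ stay fixed outside $D$.

For fixed $t\in\C\setminus D$, the function $z\mapsto t-z$ has a logarithm on $D$. Hence loops in $\Conf_m(D)$ lift to loops in $\tS$, and $\cV$ is constant in the family outside $D$. Choose a basepoint on $\partial D$, and compute $H^1(\bP^1\setminus P;\cV^r)$ by crossed homomorphisms with values in $\Q$. By van Kampen's theorem, a crossed homomorphism on $\pi_1(\bP^1\setminus P)$ consists of the following data, agreeing on the loop $\partial D$:
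\begin{itemize}
\item its values $v\in\Q^m$ on standard generators of $\pi_1(D\setminus P)$;
\item a crossed homomorphism on the fundamental group of the exterior of $D$ in $\bP^1\setminus P$, which is free of rank at most $\nu+e$.
\end{itemize}
The value of $v$ on $\partial D$ is $\sum\zeta^{j-1}v_j$. The braid group acts on the first datum as in Section \ref{sec:hurwitz}, and trivially on the second.

By Lemma \ref{lem:outer} we obtain a surjection of $\Br_m$-modules $Y(\theta)\to(\Lout)^r$, for some $\theta\colon Z\to\Q$ with $|Z|\le|\Q|^{\nu+e+1}$. Pulling back, $N^r$ is a quotient of an extension $\hat N$ of $Y(\theta)$ by $Z'^r$, and $\cG$ is a summand of $\F[\hat N]\otimes\chi$. Propositions \ref{prop:extension} and \ref{prop:costalk} now give \eqref{eq:goal}.\qed

\begin{thm}
\label{thm:betti}
For all $h\ge1$ and $i\ge0$ we have $\dim H^i(U_h;\F[\Lambda^r]\otimes\delta^\varepsilon)\le C^{i+1}$.
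\end{thm}
\begin{proof}
If $i>h$ or $h=1$ this follows from \eqref{eq:global}. Otherwise we apply Proposition \ref{prop:strata}, in which at most $2^{i+2}$ types occur. For each of them, $H^i(S_\mu;\iota^!K)$ is bounded by the groups $H^a(S_\mu;\cH^{i-a}(\iota^!K))$ for $0\le a\le i$, to which Proposition \ref{prop:stratumbound} applies with $e\le i$.
\end{proof}
Theorem \ref{thm:A} follows for arbitrary $n$ from the case of $6n$, by Notation \ref{nota:summand}.

\section{Selmer groups and ranks}
\label{sec:arithmetic}
In this section we prove Theorems \ref{thm:B} and \ref{thm:C}. Let $q$ be coprime to $6n$ and let $h\ge2$. Over $\F_q$ we take $\Lambda=R^2f_*\mu_n$. We let $\Lambda_0\subset\Lambda$ be the orthogonal complement of the classes of the zero section and of the fibre; it is a direct summand with constant complement. We recall the following facts from \cite{Landesman} and \cite[Section 3]{FLR}.
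\begin{itemize}
\item The intersection pairing gives a quadratic form $Q$ on $\Lambda_0$, which is the reduction modulo $n$ of $\mathsf H^{2h-2}\oplus(-E_8)^h$. Here $\mathsf H$ is the hyperbolic plane.
\item For $E\in U_h(\F_q)$, the group $\Sel_n(E)$ is the group of fixed points of Frobenius on the stalk of $\Lambda_0$.
\item The arithmetic monodromy lies in the orthogonal group $O=O(\Lambda_0,Q)$. The geometric monodromy contains the subgroup $\Omega\subset O$ on which the spinor norms and the Dickson invariants at all primes dividing $n$ are trivial, and it contains a reflection.
\end{itemize}
We may thus replace $n$ by $6n$, and assume $6\mid n$.

For a prime $\lambda\mid n$, the analytic rank of $E$ is the multiplicity of $1$ as an eigenvalue of Frobenius on the $\lambda$-adic version of $\Lambda_0$. Since $\Lambda_0$ is orthogonal of even rank, the determinant of Frobenius is the root number of $E$, and it equals $(-1)^{\dim\Sel_\lambda(E)}$. We denote this sign by $\delta(E)$; it is the value of $\delta$ on Frobenius.

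\subsection{Proof of Theorem \ref{thm:B}}
\label{subsec:moments}
Write $\Gamma=\bigoplus_{i=1}^r\Z/n_i$, allowing $n_i=1$, and let $h>r\ge1$.

\begin{lem}
\label{lem:orbits}
The groups $O$ and $\Omega$ have the same orbits on $\Inj(\Gamma,\Lambda_0)$, and the number of orbits is $|\Sym^2\Gamma|$.
\end{lem}
\begin{proof}
We can work one prime $\lambda$ at a time, with $n_1\ge n_2\ge\dots$ non-trivial powers of $\lambda$. An injection is a sequence of vectors $v_i\in\Lambda_0/n_i$ that are independent modulo $\lambda$. Its invariants $Q(v_i)\bmod n_i$ and $\langle v_i,v_j\rangle\bmod n_i$, for $j<i$, range in a set of size $|\Sym^2\Gamma|$, and all values are attained inside $\mathsf H^r$.

By Hensel's lemma, applied successively to $v_1,v_2,\dots$, two sequences with the same invariants have lifts to $\Z_\lambda$ with the same values of $Q$ and the same pairings. By Witt's theorem they lie in one orbit of $O$. Since $2h-2>r$, the stabiliser of a sequence in $\mathsf H^r$ contains the orthogonal group of a further hyperbolic plane, which surjects onto $O/\Omega$.
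\end{proof}

Each orbit defines a geometrically connected covering $Y\subset\Lambda^r$ of $U_h$ over $\F_q$. By the lemma, $\delta$ is geometrically non-trivial on $Y$. Let $\ell$ be one of the two smallest primes congruent to $1$ modulo $n$, with $\ell\nmid q$. Betti numbers over $\bQ_\ell$ are bounded by those over $\F_\ell$, so Theorem \ref{thm:betti} and Poincar\'e duality give
\[
\dim H_c^{2d-i}(Y_{\overline\F_q};\bQ_\ell\otimes\delta^\varepsilon)\le C^{i+1},\qquad d=\dim W_h.
\]
By Deligne's theorem, the eigenvalues of Frobenius on this group have absolute value at most $q^{d-i/2}$. For $q>4C^2$ the trace formula then gives
\begin{equation}
\label{eq:count}
\Big|\,q^{-d}\sum_{E\in U_h(\F_q)}\delta(E)^\varepsilon\,|Y_E(\F_q)|\ -\ (1-\varepsilon)\,\Big|\le\sum_{i\ge1}C^{i+1}q^{-i/2}\le\frac{2C^2}{\sqrt q}.
\end{equation}
For $\Gamma=0$ this shows $|U_h(\F_q)|=q^d(1+O(q^{-1/2}))$. Summing over the orbits we obtain the first statement of Theorem \ref{thm:B}; summing this over the cyclic groups of order dividing $n$ we obtain the second.\qed

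\subsection{The distribution of Selmer groups}
\label{subsec:distribution}
Isomorphism classes of elliptic curves of height $h$ are the $\F_q^\times$-orbits of minimal pairs in $W_h(\F_q)$ with non-zero discriminant, and all orbits with $AB\ne0$ have the same size. As $U_h(\F_q)$ has density $1-O(q^{-1/2})$ in $W_h(\F_q)$, in parts (1) and (2) of Theorem \ref{thm:C} we may choose $E$ uniformly in $U_h(\F_q)$.

Take a sequence $(q,h)\to(\infty,\infty)$. By \eqref{eq:count}, the averages of $\delta(E)^\varepsilon|\Hom(\Gamma,\Sel_n(E))|$ converge for all $\Gamma$ and $\varepsilon$, to limits independent of the sequence. The square of such a function is again of this form, so the functions are uniformly integrable. Hence every subsequence of the distributions of $\Sel_n(E)$ has a further subsequence converging to a probability measure with these moments.

We show, as in \cite{EL}, that the moments and the parity determine this measure. It is supported on $\Z/n$-modules $M$ for which the numbers $\dim M[\lambda]$, for primes $\lambda\mid n$, have a common parity, and we know the moments of its even and odd parts separately. Fix such a module $M_0$, let $d_\lambda=\dim M_0[\lambda]$, and set
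\[
\varphi_\lambda(x)=\prod_{j\ge0,\ j\neq d_\lambda,\ j\equiv d_\lambda\ (2)}(1-\lambda^{-j}x).
\]
Among the modules with the parity of $M_0$, the function $\prod_\lambda\varphi_\lambda(|M[\lambda]|)$ is supported on the finitely many $M$ with $\dim M[\lambda]=d_\lambda$ for all $\lambda$. The functions $|\Hom(\Z/n',M)|$ for $n'\mid n$ separate these modules, so after multiplying by a polynomial in them we get the indicator function of $M_0$.

The coefficient of $x^a$ in $\varphi_\lambda$ is at most $\lambda^{-a^2+O(a)}$, whereas the integral of $\prod_\lambda|M[\lambda]|^{a_\lambda}$ is at most $\prod_\lambda\lambda^{a_\lambda^2/2+O(a_\lambda)}$. We can therefore integrate term by term, and the measure of $M_0$ is determined.

Thus the distribution of $\Sel_n(E)$ has a limit as $(q,h)\to(\infty,\infty)$. We can identify it by letting first $q$ and then $h$ tend to infinity; by \cite[Theorem 1.1]{FLR} we obtain the distribution of \cite{BKLPR}. This proves Theorem \ref{thm:C}(1).

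\subsection{Ranks}
\label{subsec:ranks}
Fix an odd prime $\lambda\nmid q$. By \eqref{eq:count}, in the limit $\Sel_\lambda(E)$ has on average $\lambda$ non-zero vectors, and on average one non-zero vector with $Q(v)=0$. Hence the probability that $\Sel_\lambda(E)$ has dimension $\ge2$, or contains a non-zero isotropic vector, is at most
\[
\frac{\lambda}{\lambda^2-1}+\frac1{\lambda-1}+o(1).
\]
In all other cases $\Sel_\lambda(E)=\ker(\mathrm{Frob}-1)$ meets trivially its orthogonal complement, which is the image of $\mathrm{Frob}-1$. The eigenvalue $1$ then has multiplicity at most one modulo $\lambda$, and the analytic rank is at most one.

Since $\lambda$ is arbitrarily large, and of any two primes at least one is coprime to $q$, the analytic rank is at most one with probability tending to $1$. Its parity is equidistributed, by \eqref{eq:count} for $\Gamma=0$ and $\varepsilon=1$. The algebraic rank equals the analytic rank when the latter is $0$ \cite{Tate} or $1$ \cite{Qiu}. This proves Theorem \ref{thm:C}(2).

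Finally, by \cite{dJ} the $\limsup$ for $h\to\infty$ of the average of $3^{\operatorname{rank}E}$, over all elliptic curves, is bounded as $q\to\infty$. By the Cauchy--Schwarz inequality the curves of rank $\ge2$ contribute $o(1)$ to the average rank. This concludes the proof of Theorem \ref{thm:C}.

\appendix
\section{Deferred proofs}
\label{sec:deferred}
\subsection{Proof of Lemma \ref{lem:splitting}}
\label{subsec:splitting}
Let $w_j=\sum_{i\le j}\zeta^{i-1}v_i$, so that $w_0=0$ and $w_m=\theta(z)$. The coordinates $w_1,\dots,w_{m-1}$ identify $Y_0$ with $\Q^{m-1}$; let $e_j\colon\Q\to Y_0$ be the inclusion of the $j$\textsuperscript{th} factor. On $Y(\theta)$ we have
\[
\sigma_j=1+e_jr_j,\qquad r_j=\zeta w_{j-1}-(1+\zeta)w_j+w_{j+1}.
\]
Thus $r_je_{j-1}=\zeta$, $r_je_j=-1-\zeta$, $r_je_{j+1}=1$, and $r_je_i=0$ otherwise. The endomorphism $\sigma_j-1$ of $N$ factors through a map $\nu_j\colon Y(\theta)\to N$ lifting $e_jr_j$.

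For $|i-j|\ge2$, the commutation of $\sigma_i$ and $\sigma_j$ reads $\nu_ie_jr_j=\nu_je_ir_i$. Since $m\ge5$, one of $i,j$ has a neighbour in $\{1,\dots,m-1\}$ which is not adjacent to the other. Hence $(r_i,r_j)\colon Y_0\to\Q^2$ is surjective, and $\nu_ie_j=0$.

The braid relation for $1+a$ and $1+b$ is equivalent to $a+a^2+aba=b+b^2+bab$, which gives
\[
\nu_j+\nu_j(e_j+e_{j+1}\zeta)r_j=\nu_{j+1}+\nu_{j+1}(e_j+e_{j+1})r_{j+1}.
\]
Composing the case $j=1$ with $e_3$, and the case $j=2$ with $e_1$, we obtain
\[
\nu_2(e_1+e_2+e_3)=0,\qquad\nu_2(e_1+e_2\zeta+e_3\zeta^2)=0.
\]
As $1-\zeta$ is invertible, it follows that $\nu_2e_2=-\nu_2e_3(1+\zeta)$ and $\nu_2e_1=\nu_2e_3\zeta$; that is, $\nu_2=\nu_2e_3r_2$ on $Y_0$. Hence $\sigma_2$ fixes every element of $N$ lying over a $\sigma_2$-fixed element of $Y_0$.

By conjugation the same holds for each $\sigma_j$. Therefore $\nu_j=\tilde e_jr_j$ on $Y_0$, for a unique lift $\tilde e_j\colon\Q\to N$ of $e_j$. The subgroup $\tilde Y_0=\sum_j\tilde e_j(\Q)$ maps isomorphically onto $Y_0$, and it is invariant because $(\sigma_i-1)\tilde e_j=\tilde e_ir_ie_j$.

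\subsection{Proof of Proposition \ref{prop:euler}}
\label{subsec:euler}
We replace $\Lambda^r$ by a covering which has the same wild ramification and is given by explicit equations.

Recall from \cite[Definition 5.1]{SY} that two constructible complexes, with coefficients in possibly different finite fields, \emph{have the same wild ramification} if the following holds on each stratum of some stratification, for some compactification of the stratum: every element of $p$-power order in a local monodromy group has fixed spaces of the same virtual dimension on both. Over $\C$ this only means that the ranks agree. Such complexes have the same $\chi_c$ \cite[Proposition 0.2]{SY}, and the relation is preserved by proper direct images \cite{Yatagawa}. These results go back to Deligne--Illusie and Vidal \cite{Vidal}.

Let $\Delta=4A^3+27B^2$. A pair lies in $U_h$ if and only if every zero of $\Delta$ in $\bP^1$ is either simple, giving a nodal fibre, or double and also a zero of $A$, giving a cuspidal fibre. We split $U_h\cap\Pi$ into $O(h)$ locally closed pieces, according to the number of cuspidal fibres and the kind of fibre over $\infty$. Let $U'$ be a piece, and let $P_1,P_2\to U'$ be the finite \'etale coverings given by the nodal and cuspidal fibres.

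Let $\lambda\mid n$ be prime, and consider the direct image of $\Z/\lambda$ along $X\to\bP^1\times U'$. It has virtual rank $0$, $1$ and $2$ on the loci of smooth, nodal and cuspidal fibres. On the last two its monodromy has order at most $2$. Compactify the first so that the $j$-invariant extends. After adding a level $3$ structure, which has degree prime to $p$, the sheaf is pulled back from a modular curve, at whose cusps it is tame. On each locus the complex therefore has the same wild ramification as a constant one.

Pushing forward to $U'$, we find that $\Lambda/\lambda\Lambda\oplus(\Z/\lambda)^2$ has the same wild ramification as the permutation sheaf of $P_1\sqcup P_2\sqcup P_2$. Let $\gamma$ be a local monodromy element of $p$-power order, with $c_i$ cycles on $P_i$. Since $p\nmid n$, we obtain
\[
|(\Lambda^r)^\gamma|=\omega^{c_1+2c_2-2},\qquad\text{where }\omega=n^r.
\]
Moreover $\delta(\gamma)=1$. Let $U''\to U'$ be the covering parametrising colourings of $P_1$ with $\omega$ colours and of $P_2$ with $\omega^2$ colours; then $\gamma$ has $\omega^{c_1+2c_2}$ fixed points on its fibre. The same holds for all powers of $\gamma$, so $\F[U'']$ and $\cF^{\oplus\omega^2}$ have the same wild ramification, and
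\[
\omega^2\chi_c(U',\cF)=\chi_c(U'').
\]

Fixing the colour at $\infty$, if any, and the number of points of each colour, we split $U''$ into at most $C^h$ pieces. A point of a piece is a pair $(A,B)\in\Pi$, subject to the conditions at $\infty$, together with a factorisation
\[
\Delta=c\,F_1\cdots F_\omega\,(G_1\cdots G_{\omega^2})^2.
\]
Here $c\neq0$, the $F_i$ and $G_j$ are monic of given degrees, $\prod G_j$ divides $A$, and $D=\prod F_i\prod G_j$ is squarefree. Adjoin as variables $c^{-1}$, the coefficients of $A/\prod G_j$, and those of the unique polynomials $u,v$ of degree less than $\deg D$ with $uD+v\frac{dD}{dt}=1$. The piece becomes an affine variety defined by $O(h)$ equations in $O(h)$ variables, of degree bounded in terms of $\omega$.

By Bombieri's bound \cite{Bombieri}, see also \cite{Katz}, a variety defined by $a$ equations of degree at most $d$ in $b$ variables satisfies $|\chi_c|\le(4d+9)^{a+b}$, in any characteristic. Summing over all pieces gives $|\chi_c(U_h\cap\Pi,\cF)|\le C^h$.

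\end{document}
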